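# Hadamard matrices exist in all orders divisible by a fixed power of two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $t$ such that a Hadamard matrix of order $2^tv$ exists for every positive integer $v$. Hence the orders of Hadamard matrices have bounded gaps and positive lower density, and Hadamard's determinant bound is sharp up to an absolute constant factor in every order.

## 1. Introduction

A Hadamard matrix of order $n$ is a $\pm1$ matrix $H$ with $HH^{\mathsf T}=nI$. If one exists, we call $n$ a *Hadamard order*. Let $\gamma_m(n)$ be the largest absolute determinant of an $n\times n$ matrix over the $m$-th roots of unity. This is the central quantity of Nuñez Ponasso's thesis [11]. Hadamard's bound is $\gamma_m(n)\le n^{n/2}$, and for $m=2$ equality holds exactly at the Hadamard orders.

Let $t(v)$ be the least $t$ such that $2^tv$ is a Hadamard order. The Hadamard conjecture says that $t(v)\le2$. The following bounds were known.

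- Seberry [12] proved $t(v)\le 2\log_2v+O(1)$ in 1976.
- The coefficient was lowered by Craigen [3], by Craigen, Holzmann and Kharaghani [4], by Livinskyi [9], and by Du and Jiang [6], who reached $3/20$.
- The argument of Young [16, §3], which builds on 2026 preprints of Kolpakov and of Mark, gives $t(v)=o(\log v)$.
- Kolpakov has claimed $t(v)\le 2^{O(3^{\log^*v})}$, as reported in [5, §5].

All these bounds tend to infinity, and none implies that the Hadamard orders have positive density. Egan, Kotsireas, London and Ó Catháin [7, §5.5] ask whether the Hadamard orders contain an infinite arithmetic progression, and whether $t(v)$ is bounded. We answer both questions.

**Theorem 1.1.** *There is an absolute constant $t$ such that $2^tv$ is a Hadamard order for every positive integer $v$.*

**Corollary 1.2.** *There is an absolute constant $\kappa>0$ such that, for all $n\ge1$ and all even $m$,*
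$$\kappa\, n^{n/2}\le\gamma_m(n)\le n^{n/2}.$$

*Proof.* Brent, Osborn and Smith [2] proved $\gamma_2(n)>3^{-(d+3)}n^{n/2}$, where $n-d$ is the largest Hadamard order not exceeding $n$. Theorem 1.1 gives $d<2^t$. For even $m$ we have $\gamma_m(n)\ge\gamma_2(n)$. ∎

Our constant $t$ is very large and we do not compute it. The Hadamard conjecture itself remains open.

The proof of Theorem 1.1 uses three published results.

**(T)** (Turyn [13].) If $p\equiv1\pmod 4$ is prime and $r=(p+1)/2$, there are symmetric circulant $\pm1$ matrices $A_1,\dots,A_4$ of order $r$ with $\sum A_iA_i^{\mathsf T}=4rI$. By Williamson's array, $4r$ is then a Hadamard order.

**(BS)** (Balog and Sárközy [1].) For each $\varepsilon>0$, every sufficiently large integer $n$ is a sum of three positive integers with no prime factor above $n^\varepsilon$.

**(LZ)** (Liu and Zhan [8].) There is an absolute $\delta>0$ with the following property. Let $n$ be a sufficiently large odd integer, let $k\le n^\delta$, and let $b_1,b_2,b_3$ be coprime to $k$ with $b_1+b_2+b_3\equiv n\pmod k$. Then $n=p_1+p_2+p_3$ for some primes $p_i\equiv b_i\pmod k$.

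**Outline.** We build boundedly many weighing matrices with a common weight, a fixed power of two times $v$. Their orders differ, and we choose each order to have convenient divisors (§§3, 5). Their supports can be cut into boundedly many pieces that reassemble into complete squares (§6). Such a reassembly yields a Hadamard matrix at the cost of a bounded factor (§4).

The products in §3 follow Turyn's multiplication of sequences [14]. The use of symmetric supports for addition follows Craigen [3]. Filling the zeros of one weighing matrix with the entries of another is the idea behind Miyamoto's construction [10]. Proposition 4.1 is modelled on Wilson's lifting of designs of index $\lambda$ to index one [15].

## 2. Preliminaries

Write $[\ell]=\{0,\dots,\ell-1\}$. A *weighing matrix of weight $w$* is a square $(0,\pm1)$ matrix $W$ with $WW^{\mathsf T}=wI$. Each of its rows and columns has $w$ nonzero entries. Powers of two are Hadamard orders, and so are products of Hadamard orders.

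Groups are abelian and written additively. A sum $S+S'$ of subsets is *direct* if the sums $s+s'$ are all distinct. For a square matrix $X=\sum_gX_gz^g$ over $\mathbb Z[G]$, put $X^*=\sum_gX_g^{\mathsf T}z^{-g}$. If $XX^*=wI$ for an integer $w\neq0$, then $X^*X=wI$. When $G$ is finite we may replace $z^g$ by the permutation matrix with ones at the positions $(x,x+g)$. Then $*$ becomes transposition.

Put
$$\mathcal R=\{1\}\cup\{(p+1)/2:\ p\equiv1\ (\mathrm{mod}\ 4)\text{ prime}\}.$$
Every $r\in\mathcal R$ is odd and satisfies the conclusions of (T).

**Lemma 2.1.** *There is an absolute constant $A$ such that, for every integer $Q\ge2$, each integer $c\ge Q^A$ is a sum of at most $8$ elements of $\mathcal R$ coprime to $Q$. Hence there is an absolute constant $h$ such that every positive integer is a sum of at most $h$ elements of $\mathcal R$.*

*Proof.* Subtract at most five ones from $c$ to obtain $c'\equiv3\pmod6$. Let $Q'$ be the product of the primes dividing $6Q$. For each prime $p\ge5$, the Cauchy–Davenport theorem writes $c'$ modulo $p$ as a sum of three residues outside $\{0,1/2\}$. So there are $u_1,u_2,u_3\equiv1\pmod 6$ with $\sum u_i\equiv c'\pmod{Q'}$ and each $u_i(2u_i-1)$ coprime to $Q'$.

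Apply (LZ) with $n=2c'-3$, $k=2Q'\le12Q$ and $b_i=2u_i-1$. The numbers $(p_i+1)/2$ lie in $\mathcal R$, are congruent to $u_i$ modulo $Q'$, and sum to $c'$. For the last assertion take $Q=2$, and use ones for small integers. ∎

**Lemma 2.2.** *Let $A_1,\dots,A_k$ be square matrices over $\mathbb Z[G]$ such that all the $A_i$ and $A_i^*$ commute. There is a $2^k\times2^k$ block matrix $Z$ with*
$$ZZ^*=Z^*Z=I\otimes\sum_iA_iA_i^*.$$
*For each $i$, every block row and block column contains one block $\pm A_i$ or $\pm A_i^*$, and each of these two kinds occurs $2^{k-1}$ times in $Z$. All other blocks are zero.*

*Proof.* Put $Z_0=(0)$ and
$$Z_i=\begin{pmatrix}Z_{i-1}&I\otimes A_i\\-I\otimes A_i^*&Z_{i-1}^*\end{pmatrix}.$$
All the assertions follow by induction. ∎

## 3. Long sequences of small matrices

Let $S\subset G$ be finite, and let $X=\sum_{g\in S}X_gz^g$ have size $N$, meaning that it is $N\times N$. We call $X$

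- *full on $S$* if each $X_g$ is a $\pm1$ matrix and $XX^*=N|S|I$;
- *thin on $S$* if each row of each $X_g$ has exactly one nonzero entry, equal to $\pm1$, and $XX^*=|S|I$.

We allow $S=\varnothing$ and $X=0$. The following facts are immediate.

**(F1)** Let $X$ be thin on $S$, and let $Y$ be thin (or full) on $S'$ and of the same size. If $S+S'$ is direct, then $XY$ is thin (respectively full) on $S+S'$. In particular, a thin matrix becomes full when multiplied on the right by a Hadamard matrix.

**(F2)** A direct sum of matrices that are thin on $S$ is thin on $S$.

**(F3)** If $H$ is Hadamard of order $N$ and $g_1,\dots,g_N$ are distinct, then $H\operatorname{diag}(z^{g_1},\dots,z^{g_N})$ is thin on $\{g_1,\dots,g_N\}$. So every two-element set carries thin matrices of every even size. By (F1), so does $[2^j]$, which also carries a full matrix of size $2$.

**(F4)** Both properties are preserved by translations and by group homomorphisms that are injective on $S$. If $F$ is a finite group, a full matrix of size $N$ on $S\times F$ becomes a full matrix of size $N|F|$ on $S$ when $F$ is replaced by permutation matrices. We call this *absorbing* $F$.

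**Lemma 3.1.** *For $1\le i\le k$, let $X_i$ be full of size $N$ on $S_i\subset G$. Let $X^{(i)}=I\otimes\dots\otimes X_i\otimes\dots\otimes I$, with $X_i$ in position $i$ and with rows and columns indexed by $\mathbb Z_N^k$. Over $G\times\mathbb Z_N$, let $\Delta$ be diagonal with entry $z^{(0,\,s_1+\dots+s_k)}$ at $(s_1,\dots,s_k)$.*

*Then all the $X^{(i)}$ and $X^{(i)*}$ commute. Moreover $X^{(i)}\Delta$ is thin on $S_i\times\mathbb Z_N$, and $X^{(i)*}\Delta$ is thin on $(-S_i)\times\mathbb Z_N$.*

*Proof.* Different $X^{(i)}$ act on different tensor factors, and each $X_i$ commutes with $X_i^*$. The nonzero entries in a row of $X^{(i)}$ or $X^{(i)*}$ lie in $N$ columns that differ only in coordinate $i$. On these columns $s_1+\dots+s_k$ takes each value once. Finally, $\Delta\Delta^*=I$. ∎

**Lemma 3.2.** *Let $N$ be even and $F$ a finite group. Suppose there are full matrices of size $N$ on $[\ell_i]\times F$ for $1\le i\le k$, where $\ell_i\ge0$. Put $\ell=\sum\ell_i$. Then there is a thin matrix of size $(2N)^k$ on $[\ell]\times F\times\mathbb Z_2\times\mathbb Z_N$.*

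*Proof.* Partition the symmetric set $L=[\ell]-(\ell-1)/2$ into consecutive runs $L_i$ of $\ell_i$ elements. In $\frac12\mathbb Z\times F\times\mathbb Z_4$, put
$$S_i=(L_i\times F\times\{1\})\cup((-L_i)\times F\times\{-1\}).$$
Then $S_i=-S_i$, and the $S_i$ partition $L\times F\times\{\pm1\}$. Each $S_i$ is a direct sum of $[\ell_i]\times F\times\{0\}$ and a two-element set. So it carries a full matrix $X_i$ of size $N$.

Apply Lemma 2.2 to the $X^{(i)}$ to obtain $Z$, with $ZZ^*=N\sum|S_i|\,I$. By Lemma 3.1, each block row of $Z(I\otimes\Delta)$ consists of zero blocks and one thin block on each $S_i\times\mathbb Z_N$. Hence $Z(I\otimes\Delta)$ is thin on $L\times F\times\{\pm1\}\times\mathbb Z_N$. Translate this set, and identify $2\mathbb Z_4$ with $\mathbb Z_2$. ∎

**Lemma 3.3.** *Let $V=\mathbb Z_2^2$.*

*(a) If $m\ge1$ has $k$ ones in binary, there is a thin matrix of size $4^k$ on $[m]\times V$, and $4^{k+1}m$ is a Hadamard order.*

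*(b) If $r\in\mathcal R$, $4\mid N$ and $N\ge4r^3$, there is a thin matrix of size $N$ on $[r]\times V$.*

*Proof.* (a) Apply Lemma 3.2, with $N=2$ and $F$ trivial, to the binary expansion of $m$. For the second assertion, make the matrix full, reduce modulo $m$, and absorb $\mathbb Z_m\times V$.

(b) There are thin matrices on $[r]\times V$ of size $4r$, by (F3), and of size $4^k\le4r^2$, by (a). Since $r$ is odd and $N/4\ge r\cdot4^{k-1}$, the number $N/4$ is a nonnegative integer combination of $r$ and $4^{k-1}$. Apply (F2). ∎

**Proposition 3.4.** *For every $D\ge1$ there are positive integers $\alpha,\beta$ such that the following holds for all large $s$. With $N_*=2^\alpha(2^s+1)^\beta$, there is a full matrix of size $N_*$ on $[\ell]$ for every $\ell\le N_*^D$. In particular, taking $\ell=1$, the number $N_*$ is a Hadamard order.*

*Proof.* Fix a positive integer $d$, and let $s$ be large. Put $y=2^{\lfloor s/3\rfloor}$ and $N_0=64(2^s+1)$. Then $4y^3\le N_0\le y^4$, and $N_0$ is a Hadamard order by Lemma 3.3(a).

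*Lengths up to $y$.* By Lemma 3.3(b) and (F1), there is a full matrix of size $N_0$ on $[r]\times V$ for each $r\in\mathcal R$ with $r\le y$. Apply Lemmas 2.1 and 3.2 with $k=h$. For every $1\le w\le y$ we obtain a thin matrix of size $N_1=(2N_0)^h$ on $[w]\times F_1$, where $F_1=V\times\mathbb Z_2\times\mathbb Z_{N_0}$.

*Smooth lengths.* Let $1\le m\le y^d$ have no prime factor above $y$. Start with its prime factorisation, and merge two factors whenever their product is at most $y$. At the end any two factors have product greater than $y$, so fewer than $2d$ remain. Padding with ones, $m$ is a product of $2d$ integers in $[1,y]$.

The sum $[w]+w[w']=[ww']$ is direct. So (F1), (F3) and (F4) give a thin matrix of size $N_1$ on $[2^jm]\times F_1^{2d}$ for every $j\ge0$. Since $N_1$ is a Hadamard order, we can make it full.

*All lengths.* Write $\ell<y^{d^2}$ in base $y^d$, which is a power of two. By (BS) with $\varepsilon=1/d$, each of the $d$ digits is a sum of at most three integers with no prime factor above $y$. (Digits at most $y$ need no splitting.) So $\ell$ is a sum of at most $3d$ numbers $2^jm$ as above.

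Lemma 3.2 gives a thin matrix of size $(2N_1)^{3d}$ on $[\ell]\times F_1^{2d}\times\mathbb Z_2\times\mathbb Z_{N_1}$. Make it full and absorb the finite factors. The resulting size is
$$N_*=(2N_1)^{3d+1}(8N_0)^{2d}.$$
This has the stated form, with $\alpha,\beta$ depending only on $d$. Also $N_*\le y^{Cd}$ for an absolute constant $C$. Choose $d>CD$. ∎

## 4. From tilings to Hadamard matrices

A *pattern* on a finite set $\Omega$ is a finite multiset of subsets of $\Omega\times\Omega$. Sums and multiples of patterns are taken as multisets. The pattern $\mathcal A^{\mathsf T}$ consists of the transposes of the members of $\mathcal A$.

A pattern $\mathcal A$ is *$(w,K)$-realizable* if there exist

- a weighing matrix $W$ of weight $w$,
- maps $\varphi$ and $\psi$ from its rows and its columns to $\Omega$,
- partitions of its rows and of its columns into at most $K$ classes each, and
- an assignment of each resulting block of $W$ to a member of $\mathcal A$,

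with the following property. For each member $S$, the map $\varphi\times\psi$ sends the nonzero positions in the blocks assigned to $S$ bijectively onto $S$.

Four operations preserve realizability with a given weight.

- **Add** two patterns. Take the direct sum of the matrices; the values of $K$ add.
- **Cut** along a partition $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_k$, replacing each member by its intersections with the sets $\Omega_i\times\Omega_j$. Refine the classes; $K$ becomes $kK$.
- **Glue** disjoint members, replacing them by their union. This leaves $K$ unchanged.
- **Push** along a map $\pi:\Omega\to\Omega'$ such that $\pi\times\pi$ is injective on each member, replacing members by their images. This leaves $K$ unchanged.

**Proposition 4.1.** *Suppose the pattern consisting of $\lambda$ copies of $\Omega\times\Omega$ is $(w,K)$-realizable, where $K$, $\lambda$ and $w/|\Omega|$ are powers of two. Then $k=K\lambda^K|\Omega|/w$ is an integer, and $k^2w$ is a Hadamard order.*

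*Proof.* Index the row classes and the column classes by $\mathbb Z_K$, allowing empty classes. Index the members by $\mathbb Z_\lambda$, and let $c(i,j)$ be the member assigned to block $(i,j)$.

Let $T$ be the set of pairs $(s,f)$ with $s\in\mathbb Z_K$ and $f:\mathbb Z_K\to\mathbb Z_\lambda$. Give $((s,f),(s',g))\in T\times T$ the *colour* $f(s')-g(s)$.

Let $\Xi$ be the set of triples $(u,u',M)$, where $u,u'\in\mathbb Z_K$ and $M:\mathbb Z_K^2\to\mathbb Z_\lambda$ has the form $M(s,s')=a(s)+b(s')$. For $\xi=(u,u',M)$, define elements of $T$ by
$$\tau_i(\xi)=\bigl(i+u,\ s'\mapsto M(i+u,s')+c(i,s'-u')\bigr),$$
$$\tau'_j(\xi)=\bigl(j+u',\ s\mapsto M(s,j+u')\bigr).$$

For fixed $i,j$, the map $\xi\mapsto(\tau_i(\xi),\tau'_j(\xi))$ is a bijection from $\Xi$ onto the pairs of colour $c(i,j)$. Indeed, its values have that colour. Conversely, a pair of that colour determines $u$ and $u'$. It also prescribes one row and one column of $M$, consistently at their common entry. Exactly one function of the form $a(s)+b(s')$ has that row and column.

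Let $W'$ be the direct sum of copies of $W$ indexed by $\Xi$. In copy $\xi$, give a row $x$ of class $i$ the label $(\varphi(x),\tau_i(\xi))$, and give a column $y$ of class $j$ the label $(\psi(y),\tau'_j(\xi))$.

Every pair of labels in $(\Omega\times T)^2$ belongs to exactly one nonzero position of $W'$. The colour of its $T$-components selects a member of the pattern. Its $\Omega$-components then select a nonzero position of $W$, and the bijection above selects $\xi$.

Counting nonzero entries shows that each label is carried by exactly $|\Omega||T|/w=k$ rows and $k$ columns. So $k$ is an integer, and hence a power of two. Group the rows and columns of $W'$ by label. Every $k\times k$ block then has exactly one nonzero entry.

Let $H$ be Hadamard of order $k$. Then $(I\otimes H)W'(I\otimes H)$ is a $\pm1$ matrix of order $k|\Omega||T|=k^2w$, and its Gram matrix is $k^2wI$. ∎

## 5. Realizable patterns on a cycle

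Fix $D$, take $N_*$ as in Proposition 3.4, and put
$$N=N_*^{128},\qquad P=N^2.$$
In this section, "bounded" means bounded in terms of $D$.

Let $n=mP$. The *cell* of $i\in\mathbb Z_n$ is $\lfloor i/P\rfloor\in\mathbb Z_m$. A *band* is a set
$$\{(i,j):\ \operatorname{cell}(j)-\operatorname{cell}(i)\in S\},$$
where $S$ is a cyclic interval in $\mathbb Z_m$. The set $J=\mathbb Z_n\times\mathbb Z_n$ is a band, and so is the complement of a band. For $r\mid n$, put
$$E_r=\{(i,j):\ i\equiv j\pmod{n/r}\}.$$
This set does not depend on $P$.

All subsets of $J$ used below have the same number of elements in each row. We call that number the *degree*. The degree of a pattern is the sum of the degrees of its members.

**Proposition 5.1.** *Let $n=mP\le N_*^D$. Let $\mathcal L^+$ and $\mathcal L^-$ be lists of at most $8$ elements of $\mathcal R$ each, all dividing $m$. Let $c$ be the sum of $\mathcal L^-$. Let $\mathcal A$ consist of at most $100$ bands, the sets $E_r$ for $r\in\mathcal L^+$, and the sets $J\setminus E_r$ for $r\in\mathcal L^-$. Suppose that, for an integer $q$:*

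1. *$\mathcal A$ has degree $2q$, and its bands have total degree at least $q$;*
2. *$q-(N-1)c$ is a positive multiple of $P$.*

*Then $2^\rho(\mathcal A+\mathcal A^{\mathsf T})$ is $(8q,K_0)$-realizable, where $\rho$ and $K_0$ depend only on $D$.*

*Proof.* Let $G=\mathbb Z_m\times\mathbb Z_N$. For $r\mid m$, let $C_r$ be the subgroup of $\mathbb Z_m$ of order $r$.

**Scalar families.** Call $U\subset G$ *good* if there is a bounded family of elements $f\in\mathbb Z[G]$, with coefficients $0,\pm1$, such that $\sum ff^*=8|U|$ and the supports of the $f$ can be grouped into eight partitions of $U$.

We claim that $C_r\times U'$ is good whenever $r\in\mathcal R$ divides $m$ and $U'$ is $\{0\}$, $\mathbb Z_N$ or $\mathbb Z_N\setminus\{0\}$. By the binomial theorem, $N=2^{128\alpha}(2^s+1)^{128\beta}$ is a sum of boundedly many powers of two. So is
$$N-1=(N-2^{128\alpha})+(2^{128\alpha}-1).$$
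Thus $U'$ splits into boundedly many intervals with lengths of the form $2^j$.

On each such interval, the first row of a full matrix of size $2$ gives two elements with $f_1f_1^*+f_2f_2^*=2^{j+1}$. Multiply these by the four elements supported on $C_r$ that (T) provides. This proves the claim.

**One weighing matrix.** We use two kinds of subsets of $(G\times\mathbb Z_N)^2$.

- Let $S\subset\mathbb Z_m\times\{0\}$ be an interval and let $U$ be good, with $S+U$ direct. The *wide set* of $S+U$ is $\{((g,x),(g',x')):g'-g\in S+U\}$.
- Let $U$ be good. Its *narrow set* is $\{((g,x),(g',x')):g'-g\in U,\ x'=x\}$.

Let $\mathcal B$ be a pattern of degree $q$, consisting of at most $127$ wide sets and boundedly many narrow sets. We show that $2^\rho(\mathcal B+\mathcal B^{\mathsf T})$ is $(8q,K)$-realizable with $\rho$ and $K$ bounded.

Let the wide sets come from the sums $S_i+U_i$. Choose $X_i$ full of size $N_*$ on $S_i$, by Proposition 3.4 and (F4). Pad with zero matrices so that there are $127$ of them, and use the notation of Lemma 3.1. Apply Lemma 2.2 to all products $fX^{(i)}$, with $f$ in the family of $U_i$, to obtain $Z$.

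Let $H$ be Hadamard of order $N_*^{127}$. Form $Z'=Z(I\otimes\Delta H)$ and absorb $\mathbb Z_{N_*}$. Then $Z'$ has boundedly many blocks, each of size $N$ over $\mathbb Z[G]$, and
$$Z'Z'^*=8N\sum_i|S_i||U_i|\,I.$$
By Lemma 3.1 and (F1), a block coming from $fX^{(i)}$ has $\pm1$ coefficient matrices on $S_i+\operatorname{supp}f$, and zero coefficients elsewhere. For a block coming from its adjoint, the same holds on the negative of this set.

Apply Lemma 2.2 again, to $Z'$ and the scalar matrices $fI$ from the families of the narrow sets. Then replace $G$ by permutation matrices. The result is a weighing matrix of weight $8q$. It has $2^k$ block rows for some bounded $k$, and the rows and columns of each block are indexed by $G\times\mathbb Z_N$.

Each $f$ contributes its part of a member of $\mathcal B$ in $2^{k-1}$ blocks, and the transpose of that part in $2^{k-1}$ blocks. Gluing along the eight partitions gives $2^{k+2}(\mathcal B+\mathcal B^{\mathsf T})$. Adding copies makes the multiplier a fixed $2^\rho$.

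**Splitting $\mathcal A$ between two matrices.** Write $i=Px+Nx_1+x_2$, with $x\in[m]$ and $x_1,x_2\in[N]$. This identifies $\mathbb Z_n$, as a set, with $\mathbb Z_m\times\mathbb Z_N\times\mathbb Z_N$. The set $E_r$ is given by $x'-x\in C_r$, $x_1'=x_1$ and $x_2'=x_2$. Its complement is the disjoint union of
$$Y_r^0=\{x'-x\notin C_r\},$$
$$Y_r^1=\{x'-x\in C_r,\ x_1'\ne x_1,\ x_2'=x_2\},$$
$$Y_r^2=\{x'-x\in C_r,\ x_2'\ne x_2\}.$$

By the two hypotheses, we can split at most one band into two bands and then select bands of total degree exactly $q-(N-1)c$.

Let $\mathcal B_1$ consist of the selected bands and the sets $Y_r^1$ for $r\in\mathcal L^-$. It has degree $q$. Take $(x,x_1)$ as the coordinate in $G$. Then the bands are wide sets, and $Y^1_r$ is the narrow set of $C_r\times(\mathbb Z_N\setminus\{0\})$.

Let $\mathcal B_2$ consist of the other bands, the sets $E_r$ for $r\in\mathcal L^+$, and the sets $Y_r^0,Y_r^2$ for $r\in\mathcal L^-$. It has degree $2q-q=q$. This time take $(x,x_2)$ as the coordinate in $G$. Then:

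- the bands are wide sets;
- $E_r$ is the narrow set of $C_r\times\{0\}$;
- $Y_r^2$ is the wide set of $C_r\times(\mathbb Z_N\setminus\{0\})$;
- $Y_r^0$ is the wide set of $(\{1,\dots,m/r-1\}\times\{0\})+(C_r\times\mathbb Z_N)$.

Each of $\mathcal B_1,\mathcal B_2$ has at most $116$ wide sets. Realize both, add them, and glue. ∎

## 6. Proof of Theorem 1.1

By Lemma 3.3(a), and since Hadamard orders can be doubled, it suffices to bound $t(v)$ for large $v$. We apply Proposition 5.1 on six cycles, using two different cell sizes on each.

### Step 1. Three cell sizes

The absolute constant $D$ will be fixed in Step 2. Let $\alpha,\beta$ be as in Proposition 3.4, and put
$$P_0=2^{256\alpha},\qquad R=P_0^2\,v,\qquad q=64R.$$
Let $s$ be the least even positive integer with $(2^\alpha(2^s+1)^\beta)^D\ge5R$. Let $N_{12},N_{13},N_{23}$ be the values of $N$ in §5 for $s,s+1,s+2$ respectively. Put $P_{jk}=N_{jk}^2$, regarding the indices as unordered, and put $\Pi=P_{12}P_{13}P_{23}$.

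Since $s$ is even, the numbers $2^s+1$, $2^{s+1}+1$ and $2^{s+2}+1$ are pairwise coprime, and $3\nmid2^s+1$. So any two of the $P_{jk}$ have greatest common divisor $P_0$, and
$$\gcd(P_{12}P_{13},\ P_{12}P_{23},\ 6P_{13}P_{23})=P_0^2.$$
The minimality of $s$ gives $\Pi=O_D(R^{768/D})$.

From now on $\{j,k,l\}=\{1,2,3\}$ and $(\omega_1,\omega_2,\omega_3)=(1,1,6)$. By the gcd above, there are integers $x_1,x_2,x_3$ with
$$P_{jk}P_{jl}\mid x_j,\qquad \sum_j\omega_jx_j=32R.$$
Adding integer multiples of $\Pi(-1,7,-1)$ and $\Pi(-6,-6,2)$ preserves these conditions. So we may assume
$$24\Pi\le x_2-x_1<32\Pi\le x_3-x_1<40\Pi.$$
Then $0<x_3-x_2<x_2-x_1$ and $x_j=4R+O(\Pi)$. Put
$$d_{j,k}=32x_j+8\omega_k(x_k-x_j).$$
These numbers are multiples of $P_0$, and they satisfy
$$d_{j,k}+d_{j,l}=4q,\qquad d_{j,k}=2q+O(\Pi).$$

### Step 2. Six cycle lengths

Treat the six pairs $(j,\sigma)\in\{1,2,3\}\times\{0,1\}$ in turn. Let $Q$ be the product of $\Pi$ and all list elements chosen for earlier pairs. Choose integers $c_k,c_l$, depending on $(j,\sigma)$, such that
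$$(N_{jk}-1)c_k\equiv q\pmod{P_{jk}},\qquad (N_{jl}-1)c_l\equiv q\pmod{P_{jl}},\tag{1}$$
$$c_l-c_k=2q-d_{j,k}.\tag{2}$$
Condition (2) is symmetric in $k$ and $l$, since $d_{j,k}+d_{j,l}=4q$.

These conditions prescribe $c_k$ modulo $P_{jk}$ and modulo $P_{jl}$. Both prescribed residues are divisible by $P_0$, so they are compatible. We can therefore take $c_k$ and $c_l$ between $Q^A$ and $Q^A+O(\Pi)$. By Lemma 2.1, they are the sums of lists $\mathcal L_{j\sigma k}$ and $\mathcal L_{j\sigma l}$, each consisting of at most $8$ elements of $\mathcal R$ coprime to $Q$.

Let $Q_{j\sigma}$ be the product of the elements of these two lists. The six numbers $Q_{j\sigma}$ and $\Pi$ are pairwise coprime. By the Chinese remainder theorem, there is a least positive multiple $\theta$ of $\Pi$ such that the numbers
$$n_{j0}=x_j-\theta,\qquad n_{j1}=x_j+\theta$$
satisfy $Q_{j\sigma}\mid n_{j\sigma}$ for all six pairs. Every element of the two lists for $(j,\sigma)$ then divides both $n_{j\sigma}/P_{jk}$ and $n_{j\sigma}/P_{jl}$.

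The number $\theta$ and all the products $\Pi c_k$ are at most $\Pi^C$, for an absolute constant $C$ that does not depend on $D$. Fix $D>768C$. These numbers are then $o(R)$ as $v\to\infty$, so
$$n_{j\sigma}=(4+o(1))R.$$
From now on, "bounded" means bounded by an absolute constant.

### Step 3. Twelve patterns

On a cycle with cell size $P$, and for $P\mid\delta$, let $B(\delta)$ be the band with $S=[\delta/P]$. It has degree $\delta$. Let $\overline B(\delta)$ be its complement.

For each $(j,\sigma)$ and each $k\neq j$, define a pattern $\mathcal A_{j\sigma k}$ on $\mathbb Z_{n_{j\sigma}}$, with cell size $P_{jk}$. Start with $32$ copies of $J$ and make three changes.

1. If $k>j$, add $8\omega_k$ copies of $B(x_k-x_j)$. If $k<j$, replace $8\omega_k=8$ copies of $J$ by $\overline B(x_j-x_k)$.
2. If $\sigma=0$, add $16$ copies of $B(2\theta)$. If $\sigma=1$, replace $16$ copies of $J$ by $\overline B(2\theta)$.
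3. For each $r\in\mathcal L_{j\sigma k}$, replace a copy of $J$ by $J\setminus E_r$. For each $r\in\mathcal L_{j\sigma l}$, add $E_r$.

At most $8+16+8=32$ copies of $J$ are replaced, and there are at most $96$ bands. By (2), the degree is
$$d_{j,k}-c_k+c_l=2q.$$
The bands have total degree at least $2q-8n_{j\sigma}-c_l=(96+o(1))R\ge q$. By (1), the number $q-(N_{jk}-1)c_k$ is a multiple of $P_{jk}$, and it is positive for large $v$. Also $n_{j\sigma}\le5R$. So Proposition 5.1 applies.

On the disjoint union of the six cycles, put
$$\mathcal A=\sum_{j,\sigma}\ \sum_{k\ne j}\omega_j\mathcal A_{j\sigma k}.$$
Then $2^\rho(\mathcal A+\mathcal A^{\mathsf T})$ is $(8q,K)$-realizable with $K$ bounded. Every operation below can be mirrored on $\mathcal A^{\mathsf T}$, so we follow only $\mathcal A$.

On each cycle, every $E_r$ from one of the two patterns glues with a set $J\setminus E_r$ from the other to give $J$. This undoes the third change, and only bands remain.

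### Step 4. Matching the bands

Take five nonempty words $\mathsf a,\mathsf b,\mathsf e,\mathsf f,\mathsf g$, called *syllables*, whose letters are all distinct. Let $\Omega$ be the set of their letters. Choose the lengths so that
$$|\mathsf b|=x_3-x_2,\qquad|\mathsf a|+|\mathsf b|=x_2-x_1,\qquad|\mathsf e|=2\theta,$$
$$|\mathsf g|\equiv x_1\pmod\Pi,\qquad 0<|\mathsf g|\le\Pi,\qquad|\mathsf{egabbf}|=n_{10}.$$
Then $|\mathsf f|=(4+o(1))R$, and the other four lengths are $o(R)$. Starting at $0$, label the cycles by the following words, which have the right lengths:
$$\mathbb Z_{n_{1\sigma}}:\ \mathsf e^{1+\sigma}\,\mathsf g\,\mathsf{abb}\,\mathsf f,$$
$$\mathbb Z_{n_{2\sigma}}:\ \mathsf e^{1+\sigma}\,\mathsf g\,\mathsf{ababb}\,\mathsf f,$$
$$\mathbb Z_{n_{3\sigma}}:\ \mathsf e^{1+\sigma}\,\mathsf g\,\mathsf{abbabb}\,\mathsf f.$$

Cut along the occurrences of the syllables, and push to $\Omega$ by the labelling. Call a product of two syllables a *box*. Let $m_{j\sigma}:\Omega\to\mathbb Z$ count the occurrences of each letter on $\mathbb Z_{n_{j\sigma}}$. For a function $m$ on $\Omega$, write $m^{\otimes2}(x,y)=m(x)m(y)$. A copy of $J$ on $\mathbb Z_{n_{j\sigma}}$ becomes a collection of boxes with multiplicity function $m_{j\sigma}^{\otimes2}$.

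The sets $B$ and $\overline B$ pair off exactly, as in the following table. In each pair, $B$ lies on the shorter cycle and $\overline B$ on the longer.

| Shorter cycle | Longer cycle | Cell size | Number of pairs | Word $\mathsf u$ |
|---|---|---|---|---|
| $(1,\sigma)$ | $(2,\sigma)$ | $P_{12}$ | $8\omega_1\omega_2$ | $\mathsf{ab}$ |
| $(1,\sigma)$ | $(3,\sigma)$ | $P_{13}$ | $8\omega_1\omega_3$ | $\mathsf{abb}$ |
| $(2,\sigma)$ | $(3,\sigma)$ | $P_{23}$ | $8\omega_2\omega_3$ | $\mathsf b$ |
| $(j,0)$ | $(j,1)$ | $P_{jk}$, for each $k\ne j$ | $16\omega_j$ | $\mathsf e$ |

In each case the two sets are $B(|\mathsf u|)$ and $\overline B(|\mathsf u|)$. Moreover, when read from a suitable cell boundary, the two cycles spell $\mathsf{uy}$ and $\mathsf{uuy}$ for some word $\mathsf y$ longer than $\mathsf u$:

- In the first two rows, start just after $\mathsf g$. This position is congruent to $x_1$ modulo $\Pi$, so it is a multiple of $P_{12}$ and of $P_{13}$.
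- In the third row, start just after the first $\mathsf a$. This position is congruent to $x_1+|\mathsf a|=2x_2-x_3$ modulo $\Pi$, so it is a multiple of $P_{23}$.
- In the last row, start at $0$.

Write the band $B(|\mathsf u|)$ in block form on the cycles $\mathsf{uy}$ and $\mathsf{uuy}$. We obtain, respectively,
$$\begin{pmatrix}U&F_1\\F_2&F_3\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}U&U^c&\varnothing\\\varnothing&U&F_1\\F_2&\varnothing&F_3\end{pmatrix}.$$
Here $U$ is the part of $\mathsf u\times\mathsf u$ where the column's cell is not before the row's cell, and $U^c$ is its complement. The sets $F_1,F_2,F_3$ are the same on both cycles.

Now take the first array together with the complement of the second. Each $F_i$ occurs once with its complement. The sets $U$ and $U^c$ occur twice each. The three remaining blocks are complete.

Since $\mathsf u$ and $\mathsf y$ are concatenations of syllables, the pieces glue into boxes. Together they cover $\mathsf u\times\mathsf u$ three times, $\mathsf u\times\mathsf y$ and $\mathsf y\times\mathsf u$ twice each, and $\mathsf y\times\mathsf y$ once. So the pair has multiplicity function
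$$m_{\rm long}^{\otimes2}-(m_{\rm long}-m_{\rm short})^{\otimes2}.$$

The whole pattern has now become boundedly many boxes. Recall that each $\overline B$ replaced a copy of $J$. Writing $\mu$ for the indicator function of $\mathsf e$, the total multiplicity is therefore
$$64\sum_{j,\sigma}\omega_jm_{j\sigma}^{\otimes2}-8\sum_\sigma\sum_{j<k}\omega_j\omega_k(m_{k\sigma}-m_{j\sigma})^{\otimes2}-256\,\mu^{\otimes2}.\tag{3}$$

Put $M_\sigma=\sum_j\omega_jm_{j\sigma}$ and $M=M_0+M_1$. Since $\sum\omega_j=8$, we have $M_1-M_0=8\mu$ and
$$8\sum_j\omega_jm_{j\sigma}^{\otimes2}-\sum_{j<k}\omega_j\omega_k(m_{k\sigma}-m_{j\sigma})^{\otimes2}=M_\sigma^{\otimes2}.$$
Hence (3) equals
$$8M_0^{\otimes2}+8M_1^{\otimes2}-4(M_1-M_0)^{\otimes2}=4M^{\otimes2}.$$

### Step 5. Making the multiplicity constant

The function $M$ equals $30$, $58$ and $24$ on $\mathsf a$, $\mathsf b$ and $\mathsf e$ respectively. It equals $16$ on $\mathsf f$ and $\mathsf g$. Its total is $\sum_{j,\sigma}\omega_jn_{j\sigma}=64R$.

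Let $\Omega'=[R/16]$. We define $\pi:\Omega\to\Omega'$ so that $M$ sums to $1024$ on every fibre. The lengths of $\mathsf a,\mathsf b,\mathsf e$ are multiples of $16$. Divide each of these syllables into groups of $16$ letters, and put the $o(R)$ groups in distinct fibres. On each group the sum of $M$ is a multiple of $16$ and is at most $928$. Complete all fibres with letters of $\mathsf f$ and $\mathsf g$. This uses every letter exactly once, because $1024\,|\Omega'|=64R$.

Each fibre has at most $64$ letters. So $\Omega$ can be partitioned into $64$ sets on each of which $\pi$ is injective. Cut along this partition and push by $\pi$. We obtain boundedly many rectangles that cover every point of $\Omega'\times\Omega'$ exactly $4\cdot1024^2=2^{22}$ times.

Cut along the partition of $\Omega'$ generated by the sides of these rectangles, which has boundedly many parts. Each product of two parts now occurs exactly $2^{22}$ times. So the pieces glue into $2^{22}$ copies of $\Omega'\times\Omega'$.

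Including $\mathcal A^{\mathsf T}$ and the multiplier $2^\rho$, we conclude that $\lambda=2^{\rho+23}$ copies of $\Omega'\times\Omega'$ are $(8q,K)$-realizable. Here $K$ is bounded, and we may take it to be a fixed power of two. Also $8q/|\Omega'|=2^{13}$.

By Proposition 4.1, there is a Hadamard matrix of order
$$\bigl(2^{-13}K\lambda^K\bigr)^2\cdot8q=2^{-17}K^2\lambda^{2K}P_0^2\cdot v.$$
The coefficient of $v$ is a power of two that does not depend on $v$. This proves Theorem 1.1. ∎

## References

1. A. Balog and A. Sárközy, On sums of integers having small prime factors I, *Studia Sci. Math. Hungar.* 19 (1984), 35–47.
2. R. P. Brent, J. H. Osborn and W. D. Smith, Lower bounds on maximal determinants of ±1 matrices via the probabilistic method, arXiv:1211.3248.
3. R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard matrices, *J. Combin. Theory Ser. A* 71 (1995), 241–254.
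4. R. Craigen, W. H. Holzmann and H. Kharaghani, On the asymptotic existence of complex Hadamard matrices, *J. Combin. Des.* 5 (1997), 319–327.
5. D. Ž. Đoković, I. S. Kotsireas, K. Kumar, P. Ó Catháin and J. Seberry, Skew and symmetric Hadamard matrices, arXiv:2612.12658.
6. C. Du and Y. Jiang, Golay complementary sequences of arbitrary length and asymptotic existence of Hadamard matrices, arXiv:2401.15381.
7. R. Egan, I. S. Kotsireas, S. London and P. Ó Catháin, Recent progress in the construction of Hadamard matrices, arXiv:2610.27175.
8. M.-C. Liu and T. Zhan, The Goldbach problem with primes in arithmetic progressions, in *Analytic Number Theory (Kyoto, 1996)*, London Math. Soc. Lecture Note Ser. 247, Cambridge University Press, 1997, 227–251.
9. I. Livinskyi, *Asymptotic existence of Hadamard matrices*, M.Sc. thesis, University of Manitoba, 2012.
10. M. Miyamoto, A construction of Hadamard matrices, *J. Combin. Theory Ser. A* 57 (1991), 86–108.
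11. G. Nuñez Ponasso, *Combinatorics of Complex Maximal Determinant Matrices*, Ph.D. thesis, Worcester Polytechnic Institute, 2023.
12. J. Seberry Wallis, On the existence of Hadamard matrices, *J. Combin. Theory Ser. A* 21 (1976), 188–195.
13. R. J. Turyn, An infinite class of Williamson matrices, *J. Combin. Theory Ser. A* 12 (1972), 319–321.
14. R. J. Turyn, Hadamard matrices, Baumert–Hall units, four-symbol sequences, pulse compression, and surface wave encodings, *J. Combin. Theory Ser. A* 16 (1974), 313–333.
15. R. M. Wilson, Constructions and uses of pairwise balanced designs, *Math. Centre Tracts* 55 (1974), 18–41.
16. C. Young, An asymptotic form of the Hadamard conjecture, arXiv:2612.12372.
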